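\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=0.9in]{geometry}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\title{Curvature and linear sectors of limit shapes for inhomogeneous corner growth models with general weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study corner growth models in which i.i.d.\ weights with a general law are rescaled by random column and row parameters. These models are not known to be solvable. Under a lower bound on the hazard rate of the column parameter, we prove that the shape function has bounded curvature. An analogous result holds in every dimension. For columnwise disorder with a regular density we also locate all linear pieces. The shape function is strictly concave outside at most one sector, and for a parameter law with edge exponent $\kappa$ this sector exists exactly when $\kappa>2$.
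\end{abstract}

\section{Introduction}

In the corner growth model a cluster spreads through $\mathbb N^2$ from the corner. Given nonnegative weights $W(i,j)$, it absorbs the site $(m,n)$ at time
\[
G(m,n)=\max_{\pi}\sum_{(i,j)\in\pi}W(i,j),
\]
where $\pi$ ranges over up-right paths from $(1,1)$ to $(m,n)$. To first order the cluster is described by the concave, homogeneous \emph{shape function}
\[
g(s,t)=\lim_{n\to\infty}n^{-1}G(\lfloor ns\rfloor,\lfloor nt\rfloor).
\]
For i.i.d.\ exponential weights of mean one, $g=(\sqrt s+\sqrt t)^2$ \cite{Rost}. For general weights no formula is known, and the central questions are qualitative. Is $g$ differentiable? Is it strictly concave? Is its curvature finite and nonzero? The last property is a standard hypothesis in work on geodesics and fluctuation exponents \cite{Newman,Chatterjee}.

Emrah \cite{Emrah} computed $g$ for exponential weights with random rates $a_i+b_j$. His formula shows that $g$ is continuously differentiable, strictly concave in a cone, and linear outside it. The linear sector next to the vertical axis exists exactly when the distance of $a_1$ from the bottom of its support has a finite inverse second moment. The formula rests on product-form stationary distributions, which are not available for general weights.

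We show that this picture does not depend on solvability. Here is a representative case. Let
\[
W(i,j)=\lambda_i\,\omega(i,j),\qquad \Pb(\lambda_i>1-\delta)=\delta^\kappa\quad(0\le\delta\le1),
\]
where $\kappa>0$ and all variables are independent. Let the $\omega(i,j)$ have any common nondegenerate law on $[0,\infty)$ with mean one that is bounded or log-concave. Then there is $t_*\in(0,\infty]$ such that
\begin{enumerate}[(i)]
\item $\nabla g$ is locally Lipschitz on $(0,\infty)^2$;
\item $g(1,\cdot)$ is strictly concave on $(0,t_*)$ and has constant slope $1$ beyond $t_*$;
\item $t_*<\infty$ if and only if $\kappa>2$;
\item every subinterval of $(0,t_*)$ contains a set of positive measure on which $g(1,\cdot)$ has a finite, nonzero second derivative.
\end{enumerate}
The curvature bound (i) also holds with row disorder, under a moment condition barely stronger than finite variance, and in higher dimensions. To our knowledge it is the first curvature bound valid in all interior directions for lattice last-passage percolation with general weights.

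The disorder is essential to our arguments. They do not cover i.i.d.\ weights, although (i) applies once an arbitrarily small fraction of the columns is weakened at random. We do not obtain a uniform lower bound on the curvature, and we prove (ii)--(iv) only for columnwise disorder.

Let us describe the methods. A column with parameter $0$ has no effect on $G$. Write the parameters as an increasing function of exponential variables and shift those variables down by $\eta$. By memorylessness, the resulting environment is the original one with a fraction $1-e^{-\eta}$ of its columns removed. A change of direction is thus realized exactly by a continuous change of the weights. Since $G$ is convex in the weights, this bounds the second differences of $g$ from below. For strict concavity we treat the parameters as a random field in one dimension. On a linear piece of $g$, we show that the mean passage time across $L$ columns is within $O(\sqrt L)$ of its first-order value. Fluctuations of the field are of the same order, and they turn out to be incompatible with linearity. The threshold $\kappa=2$ comes from balancing the density of nearly extremal columns against the cost of cutting paths at them.

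\medskip\noindent\textbf{Literature review.}
The exponential model with columnwise disorder was solved by Sepp\"al\"ainen and Krug \cite{SK}. The results of \cite{Emrah} were extended to more general parameter arrays in \cite{EJS}. For general weights, the behavior of $g$ near the axes was studied by Martin \cite{Martin} in the i.i.d.\ case and by Lin and Sepp\"al\"ainen \cite{LS} with disorder along lines.

For i.i.d.\ weights, an atom at the top of the support can create a linear piece \cite{DL}. A recent manuscript \cite{OpenAI} gives proofs of strict convexity for planar exponential first-passage percolation and of differentiability for gamma weights. Janjigian, Rassoul-Agha and Sepp\"al\"ainen \cite{JRS} adapted the latter argument to prove differentiability for the planar corner growth model with general i.i.d.\ weights. We do not use these results.

Three ideas are borrowed. Bakhtin and Dow \cite{BD} prove differentiability in continuous space by shearing the environment and reusing the old optimizer; see also \cite{BE}. Our shift of the parameters replaces the shear, which the lattice lacks. The last step of our proof of strict concavity is a version of the rounding argument of Aizenman and Wehr \cite{AW}. Bounding the error in a superadditive limit through concentration goes back to Alexander \cite{Alexander}; we need a form without logarithmic loss.

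\medskip\noindent\textbf{Outline.}
Section \ref{S2} contains the statements, and Section \ref{S3} the basic properties of $g$ and of passage times across strips. The curvature bound is proved in Section \ref{S4}, the threshold in Section \ref{S5}, and strict concavity in Section \ref{S6}.

\medskip\noindent\textbf{Notation and conventions.}
We write $x_+=\max\{x,0\}$ and $x\wedge y=\min\{x,y\}$. Positive constants $c,C$ may change from line to line. When a maximizer is not unique, we select one by a fixed measurable rule.

\section{Results}\label{S2}

We use three independent i.i.d.\ families: weights $\omega(i,j)\ge0$ with $\int_0^\infty\Pb(\omega>x)^{1/2}dx<\infty$, column parameters $\lambda_i$ with law $\nu$ on $[0,1]$, and row parameters $b_j$ with an arbitrary law. Let
\begin{equation}\label{model}
W(i,j)=w(\lambda_i,b_j)\,\omega(i,j),
\end{equation}
where each $w(\cdot,b)$ is nonnegative, convex and $K$-Lipschitz on $[0,1]$, with $w(0,b)=0$. Denote by $G_0$ and $g_0$ the passage times and the shape function of the weights $\omega$. Define
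\[
q(x)=\inf\{u\ge0:\nu((u,1])\le e^{-x}\}\quad(x\in\mathbb R),\qquad
\varpi(\eta)=\sup_{x\in\mathbb R}\,[q(x+\eta)-q(x)].
\]
The function $q$ is nondecreasing, vanishes on $(-\infty,0]$, and maps the rate one exponential law to $\nu$.

\begin{thm}\label{T1}
For all $s,t,\eta>0$,
\[
g(e^\eta s,t)+g(e^{-\eta}s,t)-2g(s,t)\ \ge\ -K\eta\,\varpi(\eta)\,g_0(e^\eta s,t).
\]
\end{thm}

\begin{cor}\label{C1}
\begin{enumerate}[(a)]
\item If $\nu$ has support $[0,1]$, then $g$ is continuously differentiable on $(0,\infty)^2$.
\item Suppose that, for some $\Lambda<\infty$,
\begin{equation}\label{haz}
\nu((u+h,1])\le e^{-h/\Lambda}\,\nu((u,1])\qquad\text{for all }u,h\ge0.
\end{equation}
Then $\nabla g$ is locally Lipschitz, and $0\le -s^2\partial_s^2g\le(1+\Lambda)Kg_0$ almost everywhere.
\end{enumerate}
\end{cor}

\begin{proof}
In (a), $q$ is continuous, monotone and bounded, so $\varpi(0+)=0$. Dividing the inequality of Theorem \ref{T1} by $\eta$ and letting $\eta\downarrow0$ gives $\partial_s^+g\ge\partial_s^-g$. Concavity and homogeneity finish the proof.

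In (b), $\varpi(\eta)\le\Lambda\eta$. Dividing by $\eta^2$ gives $(s\partial_s)^2g\ge-\Lambda Kg_0$ in the sense of distributions. Now use $\partial_s^2g\le0$, $s\partial_sg\le g\le Kg_0$, and homogeneity.
\end{proof}

Condition \eqref{haz} holds for the example in the introduction. It holds with $\Lambda=1/\delta$ whenever $\nu$ dominates $\delta$ times Lebesgue measure on $[0,1]$. In particular, it holds when each column of an i.i.d.\ model is multiplied, with probability $\delta$, by an independent uniform factor.

The weights $\omega(i,j)/(a_i+b_j)$, which generalize those of \cite{Emrah}, have the form \eqref{model} if $a_i\ge\alpha>0$ and $0\le b_j\le\beta$. Take $\lambda_i=(\alpha+\beta)/(a_i+\beta)$ and $w(\lambda,b)=\lambda/(\alpha+\beta-(\beta-b)\lambda)$. Part (a) then applies if $a_1$ has support $[\alpha,\infty)$.

\begin{thm}\label{T2}
Let $d\ge2$ and $W(x)=\omega(x)\prod_{k=1}^d\lambda^{(k)}_{x_k}$ for $x\in\mathbb N^d$, with all variables independent. Assume that the $\omega(x)\ge0$ are i.i.d.\ with $\int_0^\infty\Pb(\omega>x)^{1/d}dx<\infty$, and that $\lambda^{(k)}_i$ has law $\nu_k$ on $[0,1]$. If every $\nu_k$ has support $[0,1]$, then the shape function of directed last-passage percolation is continuously differentiable on $(0,\infty)^d$. If every $\nu_k$ satisfies \eqref{haz}, then its gradient is locally Lipschitz.
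\end{thm}

The remaining results concern the \emph{columnwise model}. By this we mean that $W(i,j)=\lambda_i\omega(i,j)$, that $1$ belongs to the support of $\nu$, and that $\omega$ is nonconstant with mean one and
\begin{equation}\label{tail}
\Pb(\omega>x+h)\le Ce^{-ch}\,\Pb(\omega>x)\qquad\text{for all }x,h\ge0.
\end{equation}
Bounded, log-concave, gamma and geometric laws satisfy \eqref{tail}. By Lemma \ref{conj} below, the slope of $g(1,\cdot)$ tends to $1$ at infinity, and
\[
t_*=\inf\{t>0:\ g(1,\cdot)\text{ is affine on }[t,\infty)\}\in(0,\infty].
\]

\begin{thm}\label{T3}
In the columnwise model, suppose that $\nu$ has a density that is positive and locally Lipschitz on an open set of full $\nu$-measure. Then $g(1,\cdot)$ is strictly concave on $(0,t_*)$.
\end{thm}

\begin{thm}\label{T4}
Consider the columnwise model.
\begin{enumerate}[(a)]
\item If $\nu((1-\delta,1])\le C\delta^\kappa$ for some $\kappa>2$ and all $\delta>0$, then $t_*<\infty$.
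\item If $\nu((1-\delta,1])\ge c\delta^2$ for all small $\delta>0$, then $t_*=\infty$.
\end{enumerate}
\end{thm}

\begin{cor}\label{C2}
Assume \eqref{haz} and the hypotheses of Theorem \ref{T3}. Every subinterval of $(0,t_*)$ contains a set of positive Lebesgue measure on which $\partial_t^2g(1,t)$ exists and lies in $(-\infty,0)$.
\end{cor}

\begin{proof}
On $(0,t_*)$ the function $\partial_tg(1,\cdot)$ is locally absolutely continuous and strictly decreasing.
\end{proof}

Corollary \ref{C1}(b) cannot be improved to $g\in C^2$. For exponential $\omega$, the formula of \cite{Emrah} reads $g(1,t)=\inf_{y>1}\{yt+\E[\lambda_1 y/(y-\lambda_1)]\}$. In the example of the introduction with $\kappa>3$, its second derivative jumps at $t_*$.

\section{The shape function and passage times across strips}\label{S3}

Superadditivity and ergodicity give a deterministic, concave, homogeneous, nondecreasing limit $g$, as in \cite[Section 3]{Emrah}. It is finite because $G\le KG_0$ and $\E G_0(m,n)\le C(m+n)$ \cite{Martin}. The convergence holds almost surely and in $L^1$. The same facts hold in the setting of Theorem \ref{T2}.

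\begin{lem}\label{zero}
Deleting columns whose weights all vanish does not change $G(m,n)$. Here the passage time is $0$ if no column remains.
\end{lem}

\begin{proof}
A path in the reduced rectangle lifts to the original one by crossing the deleted columns horizontally. Conversely, the sites of a path that lie in the remaining columns form a chain in the reduced rectangle. This chain is contained in a path, and the weights are nonnegative.
\end{proof}

For the rest of this section we work in the columnwise model, with $\omega$ extended to $\mathbb Z^2$. A \emph{word} is a deterministic sequence $\lambda=(\lambda_1,\dots,\lambda_L)\in[0,2]^L$, and $|\lambda|=L$ is its length. Let $G_\lambda(z,z')$ be the passage time from $(1,z)$ to $(L,z')$ for the weights $\lambda_i\omega(i,j)$. With $\E_\omega$ denoting the average over $\omega$, set
\[
f_\lambda(\ell)=\E_\omega G_\lambda(0,\ell),\qquad
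\Phi_\lambda(y)=\sup_{\ell\ge0}\,[f_\lambda(\ell)-y\ell],\qquad
F_\lambda(y)=\E_\omega\sup_{\ell\ge0}\,[G_\lambda(0,\ell)-y\ell].
\]
Then $0\le\Phi_\lambda\le F_\lambda$, and both are convex in $y$ and in $\lambda$. Both are $0$ for the empty word. For a single letter, $\Phi_a(y)=a$ when $y\ge a$. In a concatenation of words, the pieces use independent weights, and
$G_{\lambda\mu}(z,z'')=\max_{z'}[G_\lambda(z,z')+G_\mu(z',z'')]$.

\begin{lem}\label{basic}
\begin{enumerate}[(a)]
\item For $z\le z'\le p\le p'$ we have $G_\lambda(z,p')+G_\lambda(z',p)\le G_\lambda(z,p)+G_\lambda(z',p')$. In particular, $f_\lambda$ is concave.
\item $f_{\mu\lambda\mu'}(\ell+k)\ge f_{\mu\mu'}(\ell)+f_\lambda(k)$, and hence $\Phi_{\mu\lambda\mu'}\ge\Phi_{\mu\mu'}+\Phi_\lambda$. One of $\mu,\mu'$ may be empty.
\item There are $\beta_0\in(0,1]$ and $C_1$, independent of $\lambda$ and $\ell$, such that
\[
\log\E_\omega e^{\beta(G_\lambda(0,\ell)-f_\lambda(\ell))}\le C_1\beta^2(|\lambda|+\ell)\qquad\text{for }|\beta|\le\beta_0.
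\]
\end{enumerate}
\end{lem}

\begin{proof}
(a) A path from $z$ to $p'$ meets every path from $z'$ to $p$. Exchange their final portions. Concavity follows by taking $(z,z',p,p')=(0,1,\ell,\ell+1)$ and averaging.

(b) By independence and vertical translation invariance, $\max_z[G_\mu(0,z)+G_{\mu'}(z+k,\ell+k)]$ has mean $f_{\mu\mu'}(\ell)$. Its maximizer $z$ is independent of the weights of $\lambda$. Join the two paths by a geodesic across $\lambda$ from $z$ to $z+k$.

(c) Condition on all weights off one antidiagonal. The passage time then has the form $X=\max_v(c_v+a_v\omega_v)$, with constants $c_v$ and $a_v\in[0,2]$. For $x\ge\max_vc_v$, condition \eqref{tail} gives
\[
\Pb(X>x+h)\le Ce^{-ch}\sum_v\Pb(c_v+a_v\omega_v>x)\le -Ce^{-ch}\log\Pb(X\le x).
\]
Evaluate this at an independent copy $x=X'$. The distribution function of $X$ at $X'$ stochastically dominates a uniform variable, so $\Pb(X-X'>h)\le Ce^{-ch}$. By symmetry, $\E e^{\beta(X-X')}\le e^{C_1\beta^2}$ for small $|\beta|$. By Jensen's inequality, the same conditional bound holds for each of the $|\lambda|+\ell$ martingale differences obtained by revealing the antidiagonals in turn.
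\end{proof}

The next estimate bounds the cost of cutting a word. Put $C_0=C_1+1$.

\begin{lem}\label{cut}
If $\lambda$ is the concatenation of words $\lambda^1,\dots,\lambda^r$ and $0<\beta\le\beta_0$, then
\[
F_\lambda(y)\le\sum_{k=1}^r\Phi_{\lambda^k}(y-C_0\beta)+C_0\beta|\lambda|+\frac r\beta\log\frac2{\beta^2}.
\]
\end{lem}

\begin{proof}
Let $Z_\lambda=\sum_{\ell\ge0}\E_\omega e^{\beta(G_\lambda(0,\ell)-y\ell)}$. Then $\beta F_\lambda(y)\le\log Z_\lambda$ by Jensen's inequality, and $Z_{\lambda\mu}\le Z_\lambda Z_\mu$. Lemma \ref{basic}(c) gives
\[
Z_\mu\le e^{\beta\Phi_\mu(y-C_0\beta)+C_1\beta^2|\mu|}\sum_{\ell\ge0}e^{-\beta^2\ell},
\]
and the last sum is at most $2/\beta^2$.
\end{proof}

Cut a word into letters, and note that a maximizer $\ell$ for $\Phi_\lambda(y)$ satisfies $(y-y')\ell\le\Phi_\lambda(y')-\Phi_\lambda(y)$ for $y'<y$. We obtain the following bounds:
\begin{equation}\label{linear}
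\text{if }y\ge\delta+\max_i\lambda_i,\text{ then $F_\lambda(y)$ and all maximizers for $\Phi_\lambda(y)$ are at most }C_\delta|\lambda|.
\end{equation}
In particular, $\Phi_\lambda$ is $C_\delta|\lambda|$-Lipschitz on this range of $y$.

Let $\bar\Phi_L$ and $\bar F_L$ be the averages of $\Phi_\lambda$ and $F_\lambda$ over $\lambda\sim\nu^{\otimes L}$. By superadditivity,
\[
\gamma(y)=\lim_{L\to\infty}\bar\Phi_L(y)/L=\sup_L\bar\Phi_L(y)/L
\]
exists. It is finite and convex for $y>1$. Lemma \ref{cut} with $r=1$ shows that $\bar F_L(y)/L\to\gamma(y)$ as well.

\begin{lem}\label{conj}
For $y>1$ we have $\gamma(y)=\sup_{t>0}[g(1,t)-yt]$. The slope of $g(1,\cdot)$ tends to $1$ at infinity. Moreover $t_*>0$, and $t_*<\infty$ if and only if $\gamma$ is Lipschitz on $(1,\infty)$.
\end{lem}

\begin{proof}
For each $t>0$, $f_\lambda(\lfloor tL\rfloor)/L\to g(1,t)$ in $L^1$. Since $f_\lambda$ is nondecreasing, the formula for $\gamma$ follows from \eqref{linear} by using a finite grid of values of $t$. Following the best column gives $g(1,t)\ge t$. Together with the finiteness of $\gamma$ on $(1,\infty)$, this identifies the limiting slope. The assertion about $t_*<\infty$ now follows from convex duality.

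If $t_*=0$, then $\gamma$ is constant. A greedy path gives $\gamma(y)\ge\E\lambda_1+\E(\lambda_1\omega-y)_+$, which exceeds $\E\lambda_1$ for $y$ near $1$. On the other hand, $Z_a\to\E e^{\beta a\omega}$ as $y\to\infty$ for a single letter $a$. Thus $\gamma(\infty)\le\beta^{-1}\E\log\E_\omega e^{\beta\lambda_1\omega}$, and this tends to $\E\lambda_1$ as $\beta\downarrow0$. So $\gamma$ is not constant.
\end{proof}

\section{Removing columns by shifting their parameters}\label{S4}

\begin{proof}[Proof of Theorem \ref{T1}]
Fix $m,n$, and regard $G=G(m,n)$ as a function of $\lambda\in[0,1]^m$. Let $X_1,\dots,X_m$ be independent rate one exponential variables, independent of $\omega$ and $(b_j)$. For $\theta\ge0$ put
\[
\lambda_i^\theta=q(X_i-\theta),\qquad H(\theta)=\E G(\lambda^\theta).
\]
If $X_i\le\theta$, then column $i$ vanishes. Given $X_i>\theta$, the parameter $\lambda_i^\theta$ has law $\nu$. By Lemma \ref{zero}, $H(\theta)$ is therefore the mean passage time of the original model with a $\mathrm{Binomial}(m,e^{-\theta})$ number of columns. Taking $m=\lfloor Ns\rfloor$ and $n=\lfloor Nt\rfloor$, monotonicity and the law of large numbers give
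\begin{equation}\label{thin}
H(\theta)/N\to g(e^{-\theta}s,t).
\end{equation}

Let $\pi$ be the geodesic for $\lambda$, and define
\[
D_i(\lambda)=\sum_{j:(i,j)\in\pi}\partial_\lambda w(\lambda_i,b_j)\,\omega(i,j)\ \ge0,
\]
using a one-sided derivative. Reusing $\pi$ and applying the convexity of $w$, we get
\begin{equation}\label{subgrad}
G(\lambda')\ge G(\lambda)+\sum_iD_i(\lambda)(\lambda_i'-\lambda_i).
\end{equation}
It follows that $D_i$ is nondecreasing in $\lambda_i$. Also $\sum_iD_i\le KG_0(m,n)$. Thus
\[
M(x)=\sum_i\E\big[D_i(\lambda^\eta)\,\big|\,X_i-\eta=x\big]
\]
is nonnegative, bounded and nondecreasing in $x>-\eta$, and
\[
I:=\int_{-\eta}^\infty M(x)e^{-x-\eta}\,dx\le K\,\E G_0(m,n).
\]

Write $d(x)=q(x+\eta)-q(x)\in[0,\varpi(\eta)]$, and note that $d(x)=0$ for $x\le-\eta$. Apply \eqref{subgrad} with $\lambda=\lambda^\eta$, once for $\lambda'=\lambda^0$ and once for $\lambda'=\lambda^{2\eta}$. Adding and averaging gives
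\begin{align*}
H(0)+H(2\eta)-2H(\eta)
&\ge\int_{-\eta}^\infty[d(x)-d(x-\eta)]M(x)e^{-x-\eta}\,dx\\
&=\int_{-\eta}^\infty d(x)\big[M(x)e^{-x-\eta}-M(x+\eta)e^{-x-2\eta}\big]dx\\
&\ge-\varpi(\eta)\int_{-\eta}^\infty[M(x+\eta)-M(x)]e^{-x-2\eta}\,dx\\
&\ge-\varpi(\eta)(1-e^{-\eta})I.
\end{align*}
The second inequality uses the monotonicity of $M$. Divide by $N$, apply \eqref{thin}, and replace $s$ by $e^\eta s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
The proof of Lemma \ref{zero} applies to hyperplanes $\{x_k=i\}$ of zero weights. The proof above, with such hyperplanes in place of columns, then gives the inequality of Theorem \ref{T1} in each coordinate. We argue as in Corollary \ref{C1}.

In the first case all partial derivatives exist, so the concave shape function is continuously differentiable. In the second case its distributional Hessian is negative semidefinite with locally bounded diagonal entries. Hence the Hessian is locally bounded.
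\end{proof}

\section{The threshold for a linear sector}\label{S5}

\begin{proof}[Proof of Theorem \ref{T4}(a)]
Let $\gamma_\delta$ be defined like $\gamma$, but for the parameters $\lambda_i\wedge(1-\delta)$. It is finite, convex and nonincreasing on $(1-\delta,\infty)$. We show that
\[
p_\delta=\frac{\gamma_\delta(1-\delta/2)-\gamma_\delta(1)}{\delta/2}
\]
stays bounded along $\delta=2^{-k}$.

Let $\delta$ be small and put $\beta=\delta^{\kappa/2}$, so that $C_0\beta\le\delta/4$. In a word of length $L$, call a letter \emph{special} if it exceeds $1-\delta$. The expected number of special letters is at most $C\beta^2L$. Cap the word at $1-\delta/2$, and cut it into its special letters and the stretches between them.

Apply Lemma \ref{cut} at $y=1-\delta/4$. Each special letter has $\Phi\le1$. The stretches are disjoint subwords of the word capped at $1-\delta$. By Lemma \ref{basic}(b), the sum of their values of $\Phi$ is at most the value for that word. Averaging and letting $L\to\infty$, we find
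\[
\gamma_{\delta/2}(1-\delta/4)\le\gamma_\delta(1-\delta/4-C_0\beta)+C\beta\log(1/\beta).
\]
Since $\gamma_{\delta/2}(1)\ge\gamma_\delta(1)$ and $\gamma_\delta$ is convex,
\[
p_{\delta/2}\,\delta/4\le p_\delta(\delta/4+C_0\beta)+C\beta\log(1/\beta).
\]
Therefore
\[
1+p_{\delta/2}\le(1+p_\delta)\big(1+C\delta^{\kappa/2-1}\log(1/\delta)\big).
\]
Because $\kappa>2$, the product of these factors converges, and $p=\sup_kp_{2^{-k}}$ is finite.

For dyadic $\delta$, the function $\gamma_\delta$ is thus $p$-Lipschitz on $[1,\infty)$. From $\lambda_i\wedge(1-\delta)\ge(1-\delta)\lambda_i$ we get
\[
\gamma_\delta(y)\le\gamma(y)\le(1-\delta)^{-1}\gamma_\delta((1-\delta)y).
\]
Hence $\gamma_\delta\to\gamma$ on $(1,\infty)$, and $\gamma$ is Lipschitz there. Lemma \ref{conj} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}(b)]
Fix $y>1$ and $L\ge2$. For $a\in[0,1]$, define
\[
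R(a)=\frac1L\sum_{i=1}^L\E[F_\lambda(y)\mid\lambda_i=a]-\bar F_{L-1}(y).
\]
This is the mean gain from inserting a column with parameter $a$ at a uniform position. It is convex in $a$, and $R(0)=0$ by Lemma \ref{zero}.

We first bound $R$ from below. Insert the letter $a$ between words $\mu$ and $\mu'$. For $k\ge0$ put
\[
Y_k=\sup_{z,z'}\big[G_\mu(0,z)+G_{\mu'}(z+k,z')-y(z'-k)\big],
\]
with the corresponding factor omitted if a word is empty. Every $Y_k$ has mean $F_{\mu\mu'}(y)$. Let $z$ be the maximizer for $Y_k$, and let $S_k$ be the total weight of the inserted column in rows $z,\dots,z+k$. Then $S_k$ is independent of $(Y_0,Y_k)$, and is distributed as $a$ times a sum of $k+1$ copies of $\omega$.

Use the path associated with $Y_k$ if $S_k>yk$, and the path associated with $Y_0$ otherwise. For $a\ge1/2$ and $k\ge1$, the central limit theorem gives
\[
R(a)\ge\E(S_k-yk)_+\ge c\sqrt k-(y-a)k.
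\]
Choose $k$ to be a small multiple of $(y-a)^{-2}$. There is then $\delta_0\in(0,1/2)$ such that
\begin{equation}\label{Rlow}
R(a)\ge\frac c{y-a}\qquad\text{for }1-\delta_0\le a\le1<y\le1+\delta_0.
\end{equation}
We may assume that the hypothesis on $\nu$ holds for $\delta\le\delta_0$.

Now suppose that $\gamma$ is Lipschitz on $(1,\infty)$. Let $\ell$ be the random maximizer in the definition of $F_\lambda(y)$. Let $D_i$ be the $\omega$-average of the sum of the $\omega$-weights that the optimal path collects in column $i$. As in \eqref{subgrad},
\[
m(a)=L^{-1}\sum_i\E[D_i\mid\lambda_i=a]
\]
is a nondecreasing subgradient of $R$. Furthermore,
\[
\int a\,m(a)\,\nu(da)=\frac{\bar F_L(y)+y\,\E\ell}L,\qquad
\E\ell\le\frac{\bar F_L(y')-\bar F_L(y)}{y-y'}\quad(1<y'<y).
\]
For each $y\in(1,1+\delta_0]$ we can therefore choose $L$ so that $\int a\,m\,d\nu\le C$, with $C$ independent of $y$.

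Since $m$ is nondecreasing, the lower bound on the tail of $\nu$ gives
\[
C\ge\int_{1-\delta_0}^1(1-a)m(a)\,da=\int_{1-\delta_0}^1[R(a)-R(1-\delta_0)]\,da.
\]
It also gives $R(1-\delta_0)\le m(1-\delta_0)\le C$. Hence $\int_{1-\delta_0}^1R(a)\,da\le C$. This contradicts \eqref{Rlow} as $y\downarrow1$.
\end{proof}

\section{Strict concavity}\label{S6}

Throughout this section we suppose that $g(1,\cdot)$ is affine with slope $y_*$ on an interval $[r^-,r^+]\subset(0,t_*)$, where $r^-<r^+$. We derive a contradiction. By Lemma \ref{conj}, $y_*>1$ and
\begin{equation}\label{kink}
\gamma(y)\ge\gamma(y_*)+(y_*-y)r,\qquad g(1,r)=\gamma(y_*)+y_*r\qquad\text{for }r\in[r^-,r^+].
\end{equation}
Fix $\delta\in(0,1)$ with $1+3\delta<y_*$. Fix $\sigma>0$ and dyadic rationals $r_1<r_2$ in $[r^-+3\sigma,r^+-3\sigma]$. Let $R$ be a power of two such that $Rr_1$ and $Rr_2$ are integers. Constants may depend on these choices. By \eqref{linear}, if $|y-y_*|\le\delta$ and $\lambda\in[0,1]^L$, then all maximizers for $\Phi_\lambda(y)$ are at most $C_2L$.

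For powers of two $L\ge R$, define the nonnegative quantities
\begin{gather*}
d_L(y)=L\gamma(y)-\bar\Phi_L(y),\qquad
\Delta_\lambda(\ell)=\Phi_\lambda(y_*)-f_\lambda(\ell)+y_*\ell,\\
A_L=\max_{i=1,2}\,[Lg(1,r_i)-\E f_\lambda(r_iL)].
\end{gather*}
The function $\Delta_\lambda$ is convex, and $\E\Delta_\lambda(r_iL)\le A_L$. Our first goal is to show that $A_L=O(\sqrt L)$.

\begin{lem}\label{defect}
Let $w_0$ be a power of two with $Rw_0\le L$. For $|y-y_*|\le\delta$,
\[
d_L(y)\le C\Big(\sqrt{L\log(2L/w_0)}+|y-y_*|w_0+\sum_{w\le w_0}A_{Rw}\Big),
\]
where $w$ ranges over powers of two.
\end{lem}

\begin{proof}
Fix $\lambda\in[0,1]^L$ and $\ell\le2C_2L$. Put $B(z)=G_\lambda(z,\ell)-y(\ell-z)$ for $0\le z\le\ell$, and $B(z)=-\infty$ for $z>\ell$. We bound $\max B$ by repeated bisection.

Consider a dyadic interval $[z_0,z_1]$ of length $w$, with $2\le w\le w_0$ and with midpoint $z\le\ell$. Let $\mu$ consist of the first $h=Rw$ letters of $\lambda$. Put $p_0=z_0+r_2h\ge z_1$ and $V(x)=G_\mu(x,p_0)-y(p_0-x)$. Let $p$ be the row in which the geodesic for $G_\lambda(z,\ell)$ leaves $\mu$.

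If $p\le p_0$, then Lemma \ref{basic}(a) gives $B(z)-B(z_0)\le V(z)-V(z_0)$. If $p>p_0$, it gives $B(z)-B(z_1)\le V(z)-V(z_1)$. In either case,
\begin{equation}\label{bisect}
B(z)\le\max\{B(z_0),B(z_1)\}+\max_{e=0,1}\,[V(z)-V(z_e)]_+.
\end{equation}
Both $p_0-z_0$ and $p_0-z_1$ lie in $[r_1h,r_2h]$. Hence
\[
\E_\omega[V(z)-V(z_e)]\le\Delta_\mu(r_1h)+\Delta_\mu(r_2h)+|y-y_*|w.
\]
There are at most $CL/w$ intervals of length $w$. By Lemma \ref{basic}(c), the maximum of the centered values of $V$ over all their endpoints and midpoints has mean at most
$C\sqrt{w\log(2L/w)}+C\log(2L/w)$ in absolute value. The sum of these bounds over $w$ is at most $C\sqrt L$.

Lemma \ref{basic}(c) also shows that the maximum of $B$ over multiples of $w_0$ has mean at most $\Phi_\lambda(y)+C\sqrt{L\log(2L/w_0)}$. Iterating \eqref{bisect}, we obtain
\[
\E_\omega\max_zB(z)\le\Phi_\lambda(y)+e(\lambda).
\]
Here $e(\lambda)$ does not depend on $\ell$, and its mean under $\nu^{\otimes L}$ is bounded by the right-hand side of the lemma. Rotation by $180^\circ$ gives the same bound for $\max_{0\le z\le\ell}[G_\lambda(0,z)-yz]$, with $e$ evaluated at the reversed word.

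Apply these two bounds to the halves of a word of length $2L$, taking $\ell$ to be the maximizer for that word. It follows that $\bar\Phi_{2L}(y)-2\bar\Phi_L(y)$ satisfies the asserted estimate. Finally,
\[
d_L=\sum_{k\ge0}2^{-k-1}\big(\bar\Phi_{2^{k+1}L}-2\bar\Phi_{2^kL}\big).
\]
Use the estimate in each term, with the same $w_0$.
\end{proof}

\begin{prop}\label{sqrt}
There is $M<\infty$ such that $A_L\le M\sqrt L$ for all powers of two $L\ge R$.
\end{prop}

\begin{proof}
We use induction on $L$. We will choose a large $N$, then a small $\epsilon$, and then a large $M$, with $N$ and $1/\epsilon$ powers of two. Constants $C$ do not depend on these choices. Since $A_L\le C_3L$, the claim holds when $L\le(M/C_3)^2$.

For larger $L$, put $L'=L/N$ and apply Lemma \ref{defect} at length $L'$ with $w_0=\epsilon L'$. This is permitted if $\epsilon$ is small and $M$ is large. The induction hypothesis gives
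\[
d_{L'}(y)\le\mathcal B+\sigma|y-y_*|L',\qquad
\mathcal B=C\big(\sqrt{\log(2/\epsilon)}+M\sqrt\epsilon\,\big)\sqrt{L'}.
\]
Set $\eta=\mathcal B/(\sigma L')$. Then $\eta\le C\sqrt N(\sqrt{\log(2/\epsilon)}/M+\sqrt\epsilon)$, which is at most $\delta$ for suitable $\epsilon$ and $M$.

Split a random word of length $L$ into $N$ independent words $\lambda^k$ of length $L'$. Let $\ell_k^\pm$ be maximizers for $\Phi_{\lambda^k}(y_*\mp\eta)$, so that $\ell_k^-\le\ell_k^+$. Optimality and the convexity of $\Delta_{\lambda^k}$ give
\begin{equation}\label{cap}
\Delta_{\lambda^k}(\ell)\le C_2\eta L'\le C\mathcal B\qquad\text{for }\ell_k^-\le\ell\le\ell_k^+.
\end{equation}
By \eqref{kink},
\[
\E\ell_k^+\ge\frac{\bar\Phi_{L'}(y_*-\eta)-\bar\Phi_{L'}(y_*)}\eta
\ge r^+L'-\frac{d_{L'}(y_*-\eta)}\eta\ge(r_2+\sigma)L'.
\]
Likewise, $\E\ell_k^-\le(r_1-\sigma)L'$.

Fix $i\in\{1,2\}$, and let $\mathcal F$ be the event that $r_iL\notin[\sum_k\ell_k^-,\sum_k\ell_k^+]$. Since $0\le\ell_k^\pm\le C_2L'$, Chebyshev's inequality gives $\Pb(\mathcal F\mid\lambda^k)\le C/N$ for each $k$. Off $\mathcal F$, choose integers $\ell_k\in[\ell_k^-,\ell_k^+]$ with sum $r_iL$. On $\mathcal F$, take $\ell_k=r_iL'$. Lemma \ref{basic}(b) gives
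\[
f_\lambda(r_iL)-y_*r_iL\ge\sum_k\big[\Phi_{\lambda^k}(y_*)-\Delta_{\lambda^k}(\ell_k)\big].
\]
Taking expectations and using \eqref{cap}, we find
\[
A_L\le CN\mathcal B+CA_{L'}
\le C\Big(\sqrt{N\log(2/\epsilon)}+M\sqrt{N\epsilon}+M/\sqrt N\Big)\sqrt L.
\]
This is at most $M\sqrt L$ when $N$, $\epsilon$ and $M$ are chosen in the stated order.
\end{proof}

Let $D_k(\lambda,\ell)$ be the $\omega$-average of the sum of the $\omega$-weights collected in column $k$ by the geodesic for $G_\lambda(0,\ell)$. These numbers form a subgradient of $\lambda\mapsto f_\lambda(\ell)$. They satisfy
\[
\sum_k\lambda_kD_k=f_\lambda(\ell),\qquad \sum_kD_k\le C(|\lambda|+\ell).
\]
When $\ell$ is the maximizer for $\Phi_\lambda(y_*)$ we write $D_k(\lambda)$. These numbers form a subgradient of $\lambda\mapsto\Phi_\lambda(y_*)$.

\begin{lem}\label{sparse}
For small $\epsilon>0$, every $\lambda\in[0,1]^L$, every $\ell\ge0$, and every set $S$ of at most $\epsilon L$ columns,
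\[
\sum_{k\in S}D_k(\lambda,\ell)\le C\sqrt\epsilon\log(1/\epsilon)\,L+\Delta_\lambda(\ell)/\delta.
\]
\end{lem}

\begin{proof}
We may assume that $S$ is nonempty. Obtain $\lambda'$ by adding $\delta$ to the letters in $S$. Cut $\lambda'$ into these letters and the stretches between them. Lemma \ref{cut} with $\beta=\sqrt\epsilon$, together with Lemma \ref{basic}(b) and \eqref{linear}, gives
\[
\Phi_{\lambda'}(y_*)\le\Phi_\lambda(y_*)+C\sqrt\epsilon\log(1/\epsilon)\,L.
\]
Combine this with
\[
\delta\sum_{k\in S}D_k(\lambda,\ell)\le f_{\lambda'}(\ell)-f_\lambda(\ell)\le\Phi_{\lambda'}(y_*)-\Phi_\lambda(y_*)+\Delta_\lambda(\ell).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Extend $(\lambda_k)$ to an i.i.d.\ sequence indexed by $\mathbb Z$, and let $\tau$ be the shift. Let $\lambda[u,u']=(\lambda_{-u},\dots,\lambda_{u'})$, with columns labelled by these indices. We write $\operatorname{av}_n$ for the average over $n<u,u'\le2n$.

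\emph{A stationary limit of the subgradients.} In a word of length $m$, at most $Cm/T$ columns have $D_k(\lambda)>T$. By Lemma \ref{sparse}, their total contribution to $\sum_kD_k(\lambda)$ is at most $e(T)m$, where $e(T)\to0$ as $T\to\infty$. Sum over $m\le6n+1$ and use stationarity. It follows that the variables $D_0(\lambda[u,u'])$, with $(u,u')$ uniform on $\{0,\dots,3n\}^2$, are uniformly integrable as $n$ varies.

Hence $\operatorname{av}_nD_0(\lambda[u,u'])$ converges weakly in $L^1$ along a subsequence, to a limit $\rho$. Shifting the index by a fixed $k$ changes only a vanishing fraction of the pairs $(u,u')$. By uniform integrability, along the same subsequence,
\begin{equation}\label{weak}
\operatorname{av}_nD_k(\lambda[u,u'])\to\rho\circ\tau^k\quad\text{weakly in }L^1,\qquad k\in\mathbb Z.
\end{equation}

\emph{The value of a block.} Write $\xi=(\lambda_1,\dots,\lambda_L)$. For $n\ge L$, define
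\[
\Psi_n(\xi)=\operatorname{av}_n\Big(\E\big[\Phi_{\lambda[u,u']}(y_*)\,\big|\,\xi\big]-\bar\Phi_{u+u'+1-L}(y_*)\Big).
\]
This is a convex function on $[0,1]^L$, with subgradient
\[
\bar D_k(\xi)=\operatorname{av}_n\E[D_k(\lambda[u,u'])\mid\xi].
\]
Lemma \ref{basic}(b) gives $\Psi_n(\xi)\ge\Phi_\xi(y_*)$. The average over $u'$ telescopes, so $\E\Psi_n\to L\gamma(y_*)$. For $i=1,2$, Proposition \ref{sqrt} therefore gives
\begin{equation}\label{gap}
\Gamma_i(\xi):=\Psi_n(\xi)-f_\xi(r_iL)+y_*r_iL\ge0,\qquad
\limsup_{n\to\infty}\E\Gamma_i\le M\sqrt L.
\end{equation}

\emph{Moving the block.} Fix a small $\epsilon>0$. Choose a smooth function $\varphi$ with $0\le\varphi(a)\le a$ and $\nu\{a:\varphi(a)\ne a\}\le\epsilon/2$. We take its support to be a compact subset of the open set in $(0,1)$ on which the density of $\nu$ is positive and locally Lipschitz. Set $v=\E[\varphi(\lambda_0)\rho]$.

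Fix $U>0$, and put $\theta=\pm U/\sqrt L$ and $\xi_k^\theta=\lambda_k+\theta\varphi(\lambda_k)$. For large $L$, the map $a\mapsto a+\theta\varphi(a)$ is a diffeomorphism of $[0,1]$. The law of $\xi^\theta_k$ has density $1+O(|\theta|)$ with respect to $\nu$. Thus the law of $\xi^\theta$ has a density $H$ with respect to $\nu^{\otimes L}$, and
\[
\E H^2\le(1+C\theta^2)^L\le C_U,
\]
where $C_U$ does not depend on $L$. The event $\mathcal A=\{H(\xi^\theta)\le2C_U\}$ has probability at least $1/2$.

Apply the subgradient inequality to $\Psi_n$ at $\xi^\theta$, and to $f_\cdot(r_iL)$ at $\xi$. This gives
\begin{equation}\label{compare}
0\le\E[\one_{\mathcal A}\Gamma_i(\xi^\theta)]
\le\E\Gamma_i(\xi)+\theta\,\E\Big[\one_{\mathcal A}\sum_{k=1}^L\varphi(\lambda_k)\big(\bar D_k(\xi^\theta)-D_k(\xi,r_iL)\big)\Big].
\end{equation}
We let $n\to\infty$ along the subsequence, and then $L\to\infty$.

Define $\varphi_\theta$ by $\varphi_\theta(a+\theta\varphi(a))=\varphi(a)$, so that $\varphi_\theta\to\varphi$ uniformly. After a change of variables, \eqref{weak} gives
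\[
\E\Big[\one_{\mathcal A}\sum_k\varphi(\lambda_k)\bar D_k(\xi^\theta)\Big]
\ \longrightarrow\
\E\Big[H(\xi)\one_{\{H(\xi)\le2C_U\}}\sum_k\varphi_\theta(\lambda_k)\,\rho\circ\tau^k\Big].
\]
The factor in front of the sum is bounded and has mean $\Pb(\mathcal A)$. By the $L^1$ ergodic theorem, the limit equals $\Pb(\mathcal A)Lv+o(L)$.

For the other term, $\sum_k\lambda_kD_k(\xi,r_iL)=f_\xi(r_iL)=Lg(1,r_i)+o(L)$ in $L^1$. Replacing $\lambda_k$ by $\varphi(\lambda_k)$ can only decrease this sum. With probability tending to one, it affects at most $\epsilon L$ columns. By Lemma \ref{sparse} and Proposition \ref{sqrt}, the mean decrease is at most $C\sqrt\epsilon\log(1/\epsilon)L+o(L)$.

Insert these estimates and \eqref{gap} into \eqref{compare}. The choices $(\theta>0,\ i=2)$ and $(\theta<0,\ i=1)$ yield, respectively,
\[
v\ge g(1,r_2)-C\sqrt\epsilon\log(1/\epsilon)-2M/U,\qquad v\le g(1,r_1)+2M/U.
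\]
But $g(1,r_2)-g(1,r_1)=y_*(r_2-r_1)>0$. Taking $\epsilon$ small and $U$ large gives a contradiction.
\end{proof}

\end{document}
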